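\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{defin}{Definition}[section]
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{proposition}[defin]{Proposition}
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{corr}[defin]{Corollary}
\newtheorem{claim}[defin]{Claim}
\numberwithin{equation}{section}
\def\u{\mathbf{u}}
\def\e{\mathbf{e}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\k{\kappa}
\def\o{\omega}
\def\ep{\varepsilon}
\def\pa{\partial}
\def\K{\mathcal{K}}
\def\G{\mathcal{G}}
\def\N{\mathcal{N}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Helical inviscid damping]{Nonlinear Inviscid Damping for the 3-D Euler Equations with Helical Symmetry near Columnar Flows in a Pipe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove nonlinear inviscid damping for the three-dimensional Euler equations in a circular pipe, in the class of helical flows without swirl. A monotone, spectrally stable columnar flow is asymptotically stable under small Gevrey perturbations, provided that the vorticity perturbation and the gradient of the axial background vorticity vanish near the axis and the wall. The result applies to every rotating Hagen--Poiseuille flow.
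\end{abstract}
\maketitle

\section{Introduction}
Let $(r,\theta,z)$ be cylindrical coordinates. An ideal fluid in the pipe $\{r<1\}$ obeys the Euler equations
\begin{equation}\label{euler}
\pa_t\u+(\u\cdot\nabla)\u=-\nabla \pi,\qquad \nabla\cdot\u=0,\qquad u_r|_{r=1}=0 .
\end{equation}
Every \emph{columnar flow} $u_\theta(r)\e_\theta+u_z(r)\e_z$ is a steady solution. The classical example is the rotating Hagen--Poiseuille flow
\begin{equation}\label{HP}
\Omega r\,\e_\theta+W(1-r^2)\,\e_z,\qquad \Omega\neq0,\quad W\neq0 .
\end{equation}
We ask whether a small disturbance of such a flow dies out, in spite of the absence of viscosity, so that the solution converges to a nearby columnar flow.

In two dimensions this phenomenon is called inviscid damping. The shear winds the vorticity into ever finer filaments, and the velocity which they induce decays. The main obstacle to a nonlinear theory is the cascade of echoes, in which one mode unwinds and excites the next. Bedrossian and Masmoudi \cite{BM} controlled the cascade near the planar Couette flow, in Gevrey classes of exponent $s>1/2$. Deng and Masmoudi \cite{DM} showed that it causes instability below this threshold. Ionescu and Jia treated the channel \cite{IJ1} and the point vortex \cite{IJ2}, including $s=1/2$. Spectrally stable monotone shear flows were settled by Ionescu and Jia \cite{IJ3} and by Masmoudi and Zhao \cite{MZ}, when the perturbation and the background vorticity gradient vanish near the walls. There are extensions to variable density \cite{CWZZ,Zh} and, for Couette flow, to perturbations which vanish only to infinite order at the walls \cite{HIZ}. All of these results are planar.

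Much less is known in three dimensions, where vorticity is stretched; see the survey \cite{BGM}. Gallay and Smets \cite{GS} proved spectral stability for a family of columnar vortices. Guo, Pausader and Widmayer \cite{GPW} proved nonlinear stability of rigid rotation under axisymmetric perturbations, and Miao, Ren and Zhang \cite{MRZ} proved linear decay near certain non-uniform rotations. In the last two works the decay is caused by dispersion. To our knowledge, no nonlinear inviscid damping theorem has been proved for Euler flows which depend on all three coordinates.

Some restriction on the disturbance is necessary, since Pedley \cite{Ped} showed that \eqref{HP} is linearly unstable when the rotation is fast. We consider flows which are invariant under a screw motion and orthogonal to its orbits. This class is preserved by \eqref{euler}, and its smooth members exist for all time, by the work of Dutrifoy \cite{Dut} and of Ettinger and Titi \cite{ET}. In a moving frame it contains \eqref{HP}. Lyapunov stability of steady helical flows was studied by Benvenutti \cite{Ben}.

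In this article we prove the helical counterpart of the theorems of \cite{IJ3,MZ}, for every Gevrey exponent $s>1/2$. The velocity converges uniformly to a columnar flow at the rate $t^{-1}$, its radial component decays like $t^{-2}$, and the vorticity scatters. No spectral assumption is needed for \eqref{HP}, or for perturbations with a sufficiently high rotational symmetry. We do not treat perturbations with swirl, or vorticity perturbations which reach the axis or the wall.

The helical Biot--Savart law has variable coefficients, so the planar theorems do not apply, and we give a complete proof. We take from \cite{BM} the use of coordinates adapted to the mean flow, the splitting of the nonlinearity into transport and reaction, and the idea of giving the resonant mode an extra weight. Our bound on the Green's function is of the type introduced by Jia \cite{Jia}. The linear analysis combines Kato's method of smooth perturbations \cite{Kato} with a limiting absorption principle, as in \cite{WZZ}. Two further devices keep the proof short. First, only the frequencies of the mean flow below $t^{8/9}$ enter the change of variables. The coefficients are then smoother than the solution at all resonant frequencies, and need no energy estimates of their own. Second, the weight which controls the echoes has polynomial size and resets after each echo. No commutator estimate is needed below the frequency $t^2$, so a bound on the size of the linear propagator suffices.

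Section \ref{sc:geo} reduces the problem to a planar system. Section \ref{sc:fun} contains the functional setting and the statement of the main theorem. We treat the linearized equation in Section \ref{sc:lin}, construct the weights in Section \ref{sc:wei}, and prove the theorem in Section \ref{sc:non}.

\section{Geometrical Setting and Reduction to a Planar System}\label{sc:geo}
In this section we recall the stream function formulation of helical flows and describe the steady states that we perturb.

\subsection{Helical flows without swirl}
\begin{defin}
Fix $\k\ne0$ and put $x=\theta-z/\k\in\T=\R/2\pi\Z$. A vector field is \emph{helical} if its cylindrical components depend only on $(x,r)$. It is \emph{without swirl} if $ru_\theta+\k u_z=0$.
\end{defin}
We regard $(r,x)$ as polar coordinates in the unit disc, and quote the following result.
\begin{theorem}[\cite{Dut}, {\cite[Sections 2 and 5]{ET}}]
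Let the initial velocity be smooth, divergence free, tangent to the wall, helical and without swirl. Then \eqref{euler} has a unique global smooth solution with these properties and with helical pressure. It is given by
\begin{equation}\label{vel}
u_r=-\frac{\pa_x\psi}{r},\qquad u_\theta=\frac{\k^2\pa_r\psi}{\k^2+r^2},\qquad u_z=-\frac r\k u_\theta ,
\end{equation}
where $\psi$ is smooth in the closed disc and vanishes at $r=1$. The axial vorticity $\o=(\nabla\wedge\u)_z$ obeys
\begin{equation}\label{red}
\begin{split}
&\pa_t\o+r^{-1}(\pa_r\psi\,\pa_x\o-\pa_x\psi\,\pa_r\o)=0,\\
&\frac1r\pa_r\Big(\frac{\k^2r}{\k^2+r^2}\pa_r\psi\Big)+\frac1{r^2}\pa_x^2\psi=\o .
\end{split}
\end{equation}
\end{theorem}
We write $h_k$ for the $k$-th Fourier coefficient of $h$ in $x$, so that $h_0$ is the mean. We call $U=r^{-1}\pa_r\psi_0$ the \emph{angular velocity}. It is the mean rate of change of $x$ along the particle paths.

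\subsection{Columnar flows}
The columnar flows without swirl, with their axial vorticity and angular velocity, are
\begin{equation}\label{col}
\bar\u=V(r)\Big(\e_\theta-\frac r\k\e_z\Big),\qquad \bar\o=\frac{(rV)'}r,\qquad \bar U=\frac Vr\Big(1+\frac{r^2}{\k^2}\Big).
\end{equation}
Fix $s_*\in(1/2,1)$. A function is called \emph{Gevrey} if $|\pa^\alpha h|\le C^{|\alpha|+1}(\alpha!)^{1/s_*}$ on compact sets. We use without comment that this class contains cutoff functions and is closed under products, reciprocals, compositions and inversion of diffeomorphisms. A compactly supported Gevrey function satisfies $|\hat h(\xi)|\le Ce^{-c|\xi|^{s_*}}$.

\begin{defin}\label{df:mon}
Let $J\subset(0,1)$ be a compact interval and $\ell\ge1$ an integer. A smooth flow \eqref{col} is \emph{monotone on $J$} if $\bar\o'$ is Gevrey and supported in $J$, and $\bar U'\neq0$ on $J$. It is \emph{$\ell$-stable} if, for every positive multiple $k$ of $\ell$, the Rayleigh operator
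\[
L_kh=\bar Uh-r^{-1}\bar\o'\,\Psi_k[h]
\]
has no eigenvalue, real or complex, in $L^2(J)$. Here $e^{ikx}\Psi_k[h]$ is the stream function of the vorticity $e^{ikx}h$.
\end{defin}

\subsection{The angular velocity as a coordinate}
Let $\bar\u$ be monotone on $J$. The rotation $(\theta,z)\mapsto(-\theta,-z)$ reverses the signs of $\bar U$ and $L_k$, so we may assume $\bar U'>0$ on $J$. Choose an increasing diffeomorphism $r\mapsto y$ of $[0,1]$ onto the closure of an open interval $I$, which is Gevrey in the interior and equals $\bar U$ near $J$. We denote the image of $J$ again by $J$, and fix compact intervals
\[
J\Subset J_1\Subset J_2\Subset J_3\Subset J_4\Subset I,\qquad \bar U=y\ \text{ on }J_4 .
\]
Let $\chi_1$ and $\chi$ be Gevrey cutoffs, equal to $1$ on $J_1$ and $J_3$, and supported in $J_2$ and $J_4$, respectively. From now on a prime denotes differentiation in the current radial variable. The system \eqref{red} becomes
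\begin{equation}\label{sys}
\rho\,\pa_t\o+\pa_y\psi\,\pa_x\o-\pa_x\psi\,\pa_y\o=0,\qquad \pa_y(a\,\pa_y\psi)+b\,\pa_x^2\psi=\rho\,\o,
\end{equation}
where $\rho=rr'$, $a=\k^2r/((\k^2+r^2)r')$ and $b=r'/r$ are positive Gevrey functions on $I$. When a coefficient multiplies a function supported in $J_4$, we tacitly cut it off outside a neighborhood of $J_4$. We put $\Gamma=\bar\o'/\rho$, $\tilde\o=\o-\bar\o$ and $\tilde U=U-\bar U$.

\begin{claim}
The perturbation of the angular velocity satisfies
\begin{equation}\label{mean}
\tilde U=\frac1{a\rho}\int^y\rho\,\tilde\o_0\,dy,\qquad
\pa_t\tilde U=\frac{(\tilde\o\,\pa_x\psi)_0}{a\rho}=\frac{\pa_y(a\,\pa_x\psi\,\pa_y\psi)_0}{a\rho^2},
\end{equation}
where the integral starts at the axis.
\end{claim}
\begin{proof}
We have $U=\pa_y\psi_0/\rho$, and $a\pa_y\psi_0=r(u_\theta)_0$ vanishes on the axis. This gives the first formula. Averaging \eqref{sys} gives $\rho\,\pa_t\o_0=\pa_y(\tilde\o\,\pa_x\psi)_0$. For the last equality, multiply the elliptic equation by $\pa_x\psi$ and average.
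\end{proof}

\section{Functional Setting and the Main Theorem}\label{sc:fun}
\subsection{Gevrey operators}
Fix $s\in(1/2,s_*)$. The Fourier variable on $\T\times\R$ is $\xi=(k,\eta)$, and $\jb\xi=1+|\xi|$. We identify a weight $w(\xi)$ with its Fourier multiplier, so that $\|wh\|$ is the $L^2$ norm of $w\hat h$. A positive weight is \emph{moderate} if
\[
w(k,\eta)\le Ce^{C|\eta-\eta'|^s}w(k,\eta').
\]
Constants never depend on $k$. They do not depend on time unless we say so.

\begin{defin}
Let $\tau_\zeta$ be translation by $\zeta$ in $y$. A bounded operator $T$, between Hilbert spaces on which the $\tau_\zeta$ act unitarily, is a \emph{Gevrey operator} if
\[
\|\pa_\zeta^i(\tau_\zeta T\tau_{-\zeta})\|\le C^{i+1}(i!)^{1/s_*},\qquad i\ge0 .
\]
\end{defin}
Fourier multipliers and multiplications by compactly supported Gevrey functions are examples. By the Leibniz rule, products of Gevrey operators are Gevrey. So is a bounded inverse, by induction on the identity obtained by differentiating $TT^{-1}=1$. Conjugation by $e^{i\tau y}$ does not change the constants on $L^2$. Let $\Pi_j$ be the projection on the frequencies $j-\frac12\le\eta<j+\frac12$.

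\begin{lemma}\label{lm:block}
An operator $T$ on $L^2(\R)$ is Gevrey if and only if
\[
\|\Pi_jT\Pi_{j'}\|\le Ce^{-c|j-j'|^{s_*}}.
\]
In that case $wTw^{-1}$ is Gevrey, and in particular bounded, for every moderate $w$.
\end{lemma}
\begin{proof}
The $i$-th derivative at $\zeta=0$ is the $i$-fold commutator of $\pa_y$ with $T$. On the range of $\Pi_j$, the operator $\pa_y$ differs from $\sqrt{-1}\,j$ by at most $1/2$ in norm. Hence the $(j,j')$ block of the commutator has norm between $(|j-j'|-1)_+^i$ and $(|j-j'|+1)^i$ times $\|\Pi_jT\Pi_{j'}\|$. Optimizing in $i$ gives one implication, and Schur's test gives the other. The last assertion follows because $s<s_*$.
\end{proof}

\subsection{Elliptic regularity}
For $k\neq0$ let $\mathcal V_k$ be the completion of $C_c^\infty(I)$ for the form $\int a|\psi'|^2+k^2b|\psi|^2$. Let $G_k:\mathcal V_k'\to\mathcal V_k$ be the inverse of $\pa_ya\pa_y-k^2b$. Then $\psi_k=G_k(\rho\o_k)$.

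\begin{lemma}\label{lm:green}
For any Gevrey function $\chi$ with compact support in $I$, the operators $(|k|+|\eta|)\chi G_k\chi(|k|+|\eta|)$ are Gevrey on $L^2(\R)$, uniformly in $k\neq0$.
\end{lemma}
\begin{proof}
Let $\chi_*$ be a Gevrey cutoff in $I$, equal to $1$ near the support of $\chi$, and let $Y_\zeta=y+\zeta\chi_*(y)$ for small $\zeta$. The substitution $\psi\mapsto\psi\circ Y_\zeta$ replaces $a$ and $b$ by $a(Y_\zeta)/Y_\zeta'$ and $b(Y_\zeta)Y_\zeta'$. The new coefficients differ from the old ones only on the support of $\chi_*$. They define isomorphisms $\mathcal V_k\to\mathcal V_k'$ which are Gevrey in $\zeta$, uniformly in $k$. The same is therefore true of their inverses $G_k^\zeta$. Since $Y_\zeta$ is a translation near the support of $\chi$,
\[
\tau_\zeta\,\chi G_k\chi\,\tau_{-\zeta}=(\tau_\zeta\chi)\,G_k^\zeta\,(\tau_\zeta\chi).
\]
On a compact part of $I$ the norm of $\mathcal V_k$ is equivalent to $\|(|k|+|\eta|)\psi\|$, and the lemma follows.
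\end{proof}

The next lemma is a standard persistence statement; compare \cite{LO}. It serves only to show that the norms used later are finite and continuous in time.

\begin{lemma}\label{lm:pers}
If $\tilde\o$ is initially Gevrey, and is supported in $\T\times J_3$ on a compact time interval, then $\tilde\o$ and $\chi\psi$ are Gevrey, uniformly on that interval.
\end{lemma}
\begin{proof}
In this proof constants may depend on the interval $[0,T]$. We have $\pa_t\tilde\o+\mathbf c\cdot\nabla\tilde\o=-\bar\o'c^y$, where $\mathbf c=\chi\rho^{-1}(\pa_y\psi,-\pa_x\psi)$. By Lemmas \ref{lm:block} and \ref{lm:green} and by \eqref{mean}, $\mathbf c$ is a fixed Gevrey field plus the image of $\tilde\o$ under a Gevrey operator $H^3\to H^4$ which commutes with $\pa_x$. Put
\[
e_j=(j!)^{-1/s_*}\max_{|\alpha|=j}\|\pa^\alpha\tilde\o\|_{H^3},\qquad c_j=(j!)^{-1/s_*}\max_{|\alpha|=j}\|\pa^\alpha\mathbf c\|_{H^4}.
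\]
The Leibniz rule gives $c_j\le C^{j+1}+\sum_{i\le j}C^{i+1}e_{j-i}$. The $H^3$ energy estimate and the inequality $\binom ji\binom j{i-1}^{-1/s_*}\le j-i+1$ give, for $j\ge1$,
\[
\dot e_j\le C\sum_{i=1}^j(j-i+1)c_{i-1}e_{j-i+1}+\sum_{i\le j}C^{i+1}c_{j-i}.
\]
Since the solution is smooth, $e_0\le C$. Hence, for small $\lambda$, the sum $E=\sum_{j=1}^{j_0}\lambda^je_j$ obeys
\[
\pa_tE\le C_1(1+E)\lambda\pa_\lambda E+C_1\lambda,
\]
with $C_1$ independent of $j_0$. Along $\lambda=\lambda_0e^{-2C_1t}$ we get $dE/dt\le C_1\lambda_0$ as long as $E\le1$. For small $\lambda_0$ this bound persists on $[0,T]$, and we let $j_0\to\infty$.
\end{proof}

\subsection{Statement of the main theorem}
\begin{theorem}[Main theorem]\label{th:main}
Let $1/2<s_*<1$, and let the flow \eqref{col} be monotone on $J$ and $\ell$-stable. For every $B>0$ there is $\ep_0>0$ with the following property. Let $\u$ be a helical solution without swirl whose initial axial vorticity is $\bar\o+\tilde\o_{\rm in}$. Assume that $\tilde\o_{\rm in}$ vanishes for $r\notin J$, has period $2\pi/\ell$ in $x$, and satisfies
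\[
|\pa_{x,r}^\alpha\tilde\o_{\rm in}|\le\ep B^{|\alpha|}(\alpha!)^{1/s_*}\quad\text{for all }\alpha,\qquad \ep\le\ep_0 .
\]
Then there are a columnar flow $\u_\infty$ without swirl, with angular velocity $U_\infty$, and a smooth function $\o_\infty$, such that $\|\u_\infty-\bar\u\|_{L^\infty}\le C\ep$ and, for all $t\ge0$ and $j\ge0$,
\begin{gather}
\|u_r(t)\|_{L^\infty}\le\frac{C\ep}{(1+t)^2},\qquad \|\u(t)-\u_\infty\|_{L^\infty}\le\frac{C\ep}{1+t},\label{damp}\\
\|\o(t,x+tU_\infty(r),r)-\o_\infty(x,r)\|_{C^j}\le\frac{C_j\ep}{1+t}.\label{scat}
\end{gather}
Moreover, $\ell$-stability need not be assumed if $\ell$ exceeds a constant which depends only on $\bar\u$ and $J$.
\end{theorem}

\begin{corr}
In the frame moving with velocity $W\e_z$, the conclusions of Theorem \ref{th:main} hold for every flow \eqref{HP}, with $\k=\Omega/W$, $\ell=1$ and any compact interval $J\subset(0,1)$.
\end{corr}
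\begin{proof}
In this frame \eqref{HP} is \eqref{col} with $V=\Omega r$. Thus $\bar\o=2\Omega$, and $L_k$ is multiplication by $\bar U=\Omega+W^2r^2/\Omega$, which has no eigenvalues.
\end{proof}

We shift time so that the data are given at $t=1$. This only changes $\o_\infty$. By uniqueness, all modes of the solution lie in $\ell\Z$.

\section{Proof of Linear Stability}\label{sc:lin}
Put $K_k=-\Gamma\chi G_k\chi\rho$, so that $L_k=y+K_k$ on $L^2(J)$. After the shear is factored out, the linearized equation is $\pa_th+\K h=0$. Here $\K$ vanishes on the zero mode, and acts on the mode $k\ne0$ as $ik\,e^{ikty}K_ke^{-ikty}$. Let $S_k(t,t')$ be the solution operator for the mode $k$.

\begin{proposition}\label{pr:lin}
The operators $S_k(t,t')$ are Gevrey on $L^2(\R)$, uniformly in $t\ge t'$ and $k\in\ell\Z$.
\end{proposition}
\begin{proof}
By complex conjugation we may assume $k>0$. Let $Q=\jb\eta^{3/4}$ and $T=QK_kQ$. By Lemma \ref{lm:green}, $T$ is uniformly Gevrey and $\|T\|\lesssim k^{-1/2}$. For $\operatorname{Im}c>0$ put
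\[
E(c)=Q^{-1}(y-c)^{-1}Q^{-1}=i\int_0^\infty e^{ic\tau}Q^{-1}e^{-i\tau y}Q^{-1}\,d\tau .
\]
The Fourier kernel of $E(c)$ is bounded by $Q(\eta)^{-1}Q(\eta')^{-1}$. So $E(c)$ is uniformly Hilbert--Schmidt, and it extends continuously to $\operatorname{Im}c\ge0$. We first show that
\begin{equation}\label{lap}
\|(1+E(c)T)^{-1}\|\le C,\qquad \operatorname{Im}c\ge0 .
\end{equation}
We have $\|E(c)T\|\le1/2$ if $k$ is large. The same holds if $|c|$ is large, because the range of $K_k$ is supported in $J$. The remaining pairs $(k,c)$ form a compact set, so by the Fredholm alternative it suffices to prove injectivity.

An element of the kernel gives $h\in H^{-3/4}$ with
\[
h=(y-c-i0)^{-1}\Gamma\psi,\qquad \psi=\chi G_k(\chi\rho h)\in H^1 .
\]
If $\operatorname{Im}c>0$, then $h\in L^2(J)$. Let $c$ be real. The pairing of $\rho h$ with $\psi$ is real, since $G_k$ is symmetric. By the Plemelj formula its imaginary part is $\pi(\rho\Gamma|\psi|^2)(c)$. Hence $\Gamma\psi$ vanishes at $c$, and Hardy's inequality again gives $h\in L^2(J)$. In both cases $L_kh=ch$, so $h=0$. This proves \eqref{lap}. It is the only use of $\ell$-stability in the article, and it is not needed for large $k$.

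Now use the time variable $\tau=kt$. Let $Q_\tau=\jb{\eta-\tau}^{3/4}$ and $T_\tau=e^{i\tau y}Te^{-i\tau y}$. The equation reads $\pa_\tau h=-iQ_\tau^{-1}T_\tau Q_\tau^{-1}h$. Let $\mathcal H=L^2(\R_\tau;L^2(\R))$, and define $\mathbf V:L^2\to\mathcal H$ and $\mathbf W,\mathbf T:\mathcal H\to\mathcal H$ by
\[
(\mathbf Vh)(\tau)=Q_\tau^{-1}h,\quad (\mathbf WF)(\tau)=\int_{-\infty}^\tau Q_\tau^{-1}Q_{\tau'}^{-1}F(\tau')\,d\tau',\quad (\mathbf TF)(\tau)=T_\tau F(\tau).
\]
The operators $\mathbf V$ and $\mathbf W$ are bounded, because $\int\jb{\eta-\tau}^{-3/2}d\tau<\infty$, and they commute with translations in $y$. The operator $\mathbf T$ is Gevrey.

After multiplication of $F(\tau)$ by $e^{-i\tau y}$, the operator $i\mathbf W\mathbf T$ becomes a causal convolution in $\tau$ with Laplace transform $E(c)T$. By \eqref{lap} and the Paley--Wiener theorem, $1+i\mathbf{WT}$ has a uniformly bounded causal inverse. Duhamel's formula for $F(\tau)=Q_\tau^{-1}h(\tau)$ then gives
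\[
S_k(t,t')=1-i\mathbf V^*\,1_{[kt',kt]}\,\mathbf T\,(1+i\mathbf{WT})^{-1}1_{[kt',\infty)}\mathbf V .
\]
Every factor is uniformly Gevrey.
\end{proof}

\begin{corr}\label{cr:lin}
Let $A(t,\xi)$ and $\mu(t,\xi)$ be moderate weights with $-\pa_t\log A\ge c\mu^2$. If $\pa_th+\K h=F$, and $h$ has modes in $\ell\Z$, then
\[
\|Ah(T)\|^2+\int_1^T\|\mu Ah\|^2dt\lesssim\|Ah(1)\|^2+\int_1^T\|\mu^{-1}AF\|^2dt .
\]
\end{corr}
\begin{proof}
Fix $k$, and put $F_j=\|\Pi_jF_k\|$ and $H_j(t)=\|\Pi_jh_k(1)\|+\int_1^tF_j$. By Duhamel's formula, Proposition \ref{pr:lin} and Lemma \ref{lm:block},
\[
\|\Pi_jh_k(t)\|\lesssim\sum_{j'}e^{-c|j-j'|^{s_*}}H_{j'}(t).
\]
If $A_j,\mu_j$ denote the values of the weights at $(t,k,j)$, then
\[
\frac d{dt}(A_jH_j)^2+c(\mu_jA_jH_j)^2\le c^{-1}(\mu_j^{-1}A_jF_j)^2 .
\]
Integrate, sum over $j$ and $k$, and use that $A$ and $\mu A$ are moderate.
\end{proof}

\section{Construction of the Weights}\label{sc:wei}
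\subsection{The main weight}
For $t\ge1$ we put
\begin{gather*}
\delta=\min(s-\tfrac12,\tfrac19),\qquad N=t^{8/9},\qquad \Lambda=(1+t^{-\delta})\jb\xi^s,\\
R=t^{-1-\delta}\jb\xi^s,\qquad \varpi=\min(1,\jb\xi/t^2).
\end{gather*}
Thus $\pa_t\Lambda=-\delta R$. Since $2\delta\le2s-1$,
\begin{equation}\label{room}
\varpi\le t^{-\delta}R .
\end{equation}
By concavity, if $\jb{\xi'}\le c\jb\xi$ then
\begin{equation}\label{conc}
\Lambda(\xi+\xi')\le\Lambda(\xi)+\vartheta_c\Lambda(\xi'),\qquad \vartheta_c=\big((1+c)^s-1\big)c^{-s}<1 .
\end{equation}

The mode $k\ne0$ is resonant when $\eta$ is close to $kt$. We define
\[
D=|k|+|\eta-kt|,\qquad m=1+t/D\quad(k\ne0),\qquad m=1\quad(k=0).
\]
With $d=\operatorname{dist}(\eta,t\Z\setminus\{0\})$ we also define
\[
\nu=\frac{\jb\eta}{\jb\eta+td},\qquad \mu=(R+\nu)^{1/2},\qquad \tilde\mu=t^{-\frac{1+\delta}2}+\mu\min(1,\jb\xi/t)^{18}.
\]
Then $\tilde\mu\le2\mu$. Moreover $\tilde\mu\approx\mu$ for $\jb\xi\ge t/2$, and $\tilde\mu\approx t^{-(1+\delta)/2}$ for $\jb\xi\le t^{17/18}$. For $k\ne0$ the definitions give $t\le\jb\xi D$, $\jb\xi\le3tD$, and
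\begin{align}
&\jb\xi/D^2\lesssim\varpi&&\text{if }D\ge t/4,\label{nonres}\\
&\jb\xi\approx|k|t,\quad \nu\approx|k|/D&&\text{if }|\eta-kt|\le t/2 .\label{res}
\end{align}
A weight is \emph{tempered} if $w(\xi+\xi')\le C\jb{\xi'}^Cw(\xi)$. The function $\jb\eta/t+d$ is uniformly Lipschitz in $\eta$ and bounded below. Hence $\nu$, $\mu$ and $\tilde\mu$ are tempered, as is $\varpi$. The weights $D$ and $m$ are tempered in $\eta$ for fixed $k$.

Let $\beta$ be an even smooth cutoff with values in $[0,1]$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$. Define $M$ by
\[
\log M=2\beta(|\xi|/t^2)\sum_{l\in\Z\setminus\{0\}}\beta(\eta/t-l)\operatorname{arsinh}(\eta/l-t).
\]
At most one term of the sum is nonzero. We have $|\log M|\le2\log(1+t)$, and $M=1$ if $|\eta|\le t/2$ or $|\xi|\ge t^2/2$.

\begin{lemma}\label{lm:A}
The weight $M$ is tempered. There is $C_0>0$ such that
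\[
A=e^{\Lambda+C_0/t}Mm\qquad\text{satisfies}\qquad -\pa_t\log A\ge c\mu^2 .
\]
\end{lemma}
\begin{proof}
Treating $k$ as a real variable, we have
\[
|\pa_k\log M|\lesssim\frac{\log(1+t)}t,\qquad |\pa_\eta\log M|\lesssim\frac{\log(1+t)}t+\frac1{1+d}.
\]
Integration shows that $M$ is tempered for shifts $|\xi'|\le\sqrt t$. For larger shifts we use the bound on $|\log M|$.

In $\pa_t\log M$, the terms in which a cutoff is differentiated are $O(\varpi\log(1+t))$, and the remaining term is nonpositive. For $k\ne0$,
\[
\pa_t\log m=\frac{|k|+\eta\operatorname{sgn}(\eta-kt)}{D(D+t)}.
\]
By \eqref{nonres} this is $O(\varpi)$ if $|\eta-kt|\ge t/4$. Otherwise it is at most $|k|/D+1/t\le|k|/D+C\varpi$.

Suppose that $|\xi|\le t^2/4$ and $d=|\eta-lt|\le t/4$. Then
\[
-\pa_t\log M\ge\frac{2|l|}{|l|+d},\qquad \pa_t\log m\le\frac{|l|}{|l|+d}+C\varpi,\qquad \nu\approx\frac{|l|}{|l|+d}.
\]
Outside this region $\nu\lesssim\varpi$ and $\pa_t\log m\lesssim\varpi$. So in all cases
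\[
-\pa_t\log(Mm)\ge c\nu-C\varpi\log(1+t).
\]
By \eqref{room} and $\varpi\le1$, the last term is at most $\frac\delta2R+C_0t^{-2}$ in absolute value.
\end{proof}

Since $\jb{\xi/N}^9\gtrsim t$ for $|\eta|\ge t/2$, we also have
\begin{equation}\label{Alow}
A\gtrsim e^\Lambda\jb{\xi/N}^{-18},\qquad D^{-1}\lesssim(|k|t)^{-1}\jb{\xi/N}^9\quad(k\neq0).
\end{equation}

The sizes of the two components of the velocity will be described by
\[
\sigma_1=\frac{\jb\xi}{D^2},\quad \sigma_2=\frac{|k|}{D^2}\quad(k\ne0),\qquad
\sigma_1=\sigma_2=\min\Big(\frac{\jb\eta^{5/4}}{t^2},\frac1{\jb\eta}\Big)\quad(k=0).
\]
The two expressions in the minimum are equal at $\jb\eta=N$. In all cases $\sigma_i\lesssim t^{-2}\jb\xi^3$. The next lemma contains the analysis of the echoes.

\begin{lemma}\label{lm:echo}
We have $m\varpi\lesssim\mu\tilde\mu$. If $i=2$, or if $i=1$ and $k'\ne0$, then
\begin{equation}\label{echo}
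\sigma_i(\xi)\,m(\xi+\xi')\lesssim\jb{\xi'}^C(m\mu\tilde\mu)(\xi).
\end{equation}
In particular $\sigma_2\lesssim\mu\tilde\mu$.
\end{lemma}
\begin{proof}
If $k\ne0$ and $D<t/2$, then $m\varpi\lesssim|k|/D\approx\nu\lesssim\mu\tilde\mu$ by \eqref{res}. Otherwise $m\le3$. We then use \eqref{room} if $\jb\xi\ge t/2$. If $\jb\xi\le t/2$, we use
\begin{equation}\label{mumu}
\mu\tilde\mu\ge t^{-1-\delta}\jb\xi^{s/2}
\end{equation}
and $\delta\le s/2$. This proves the first assertion. We prove \eqref{echo} in three cases.

\emph{Case 1: $k\ne0$ and $D\ge t/2$, or $k=0$ and $|\eta|\ge t/4$.} Here $\sigma_i(\xi)\lesssim\varpi(\xi)$. Apply the first assertion at $\xi+\xi'$, and use that $\varpi,\mu,\tilde\mu$ are tempered.

\emph{Case 2: $k\ne0$ and $D<t/2$.} If $k'\ne0$, then $|\eta+\eta'-(k+k')t|\ge t/2-|\eta'|$, so $m(\xi+\xi')\lesssim\jb{\xi'}$. Also $\sigma_i/m\lesssim|k|/D\approx\nu$ at $\xi$. If $k'=0$, then $i=2$. In this case $m(\xi+\xi')\lesssim\jb{\xi'}m(\xi)$ and $\sigma_2\le|k|/D\approx\nu$.

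\emph{Case 3: $k=0$ and $|\eta|<t/4$.} Again $m(\xi+\xi')\lesssim\jb{\xi'}$. Moreover $\sigma_i\jb\eta^{-s/2}\le N^{-1-s/2}\le t^{-10/9}\le t^{-1-\delta}$, and we conclude by \eqref{mumu}.
\end{proof}

\subsection{Products and compositions}
For $j\in\Z$ we use the time dependent norms
\[
\|h\|_j=\|e^\Lambda\jb{\xi/N}^jh\|,\qquad \|h\|_j^*=\|\jb\xi^{-5/4}h\|_j .
\]
A weight is \emph{admissible} if it equals $e^\Lambda\jb\xi^{-\gamma}w_0$ with $\gamma\ge0$, where $w_0$ is tempered in $\eta$ for fixed $k$, and is comparable to a function of $(t,k)$ on the set $\jb\xi\le\frac12t^{17/18}$. The weights $A$ and $A\tilde\mu$ are admissible. For $k\neq 0$, so are their products with $D$, $D^2$, $\sigma_1^{-1}$ and $\sigma_2^{-1}$. All of them are moderate.

\begin{lemma}\label{lm:prod}
For every $j\in\Z$,
\[
\|h_1h_2\|_j\lesssim\|h_1\|_j\|h_2\|_j,\qquad \|h_1h_2\|_j^*\lesssim\|h_1\|_j\|h_2\|_j^* .
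\]
If $w$ is admissible and $n$ is large enough, then $\|w(\alpha h)\|\lesssim\|\alpha\|_n\|wh\|$ for all functions $\alpha$ of the radial variable alone.
\end{lemma}
\begin{proof}
Let $\mathfrak n$ be the smaller of the brackets of the two interacting frequencies. By \eqref{conc}, the factor $e^\Lambda$ distributes over the product with a gain $e^{-c\mathfrak n^s}$. The factors $\jb{\xi/N}^j$ and $\jb\xi^{-\gamma}$ distribute as claimed, at the cost of a power of $\mathfrak n$. We are left with a gain $\mathfrak n^{-2}$, and Young's inequality gives the first two bounds.

For the third, it remains to check that
\[
w_0(k,\eta+\zeta)\lesssim\mathfrak n^C\jb{\zeta/N}^Cw_0(k,\eta),\qquad \mathfrak n=\min(\jb\zeta,\jb{k,\eta}).
\]
This follows from temperedness if $\mathfrak n=\jb\zeta$. It also does if $\jb\zeta\ge\frac14t^{17/18}$, because then $\jb\zeta\lesssim\jb{\zeta/N}^{17}$. In the remaining case both frequencies lie in the set where $w_0$ is comparable to a function of $(t,k)$.
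\end{proof}

We fix $n$ so large that the lemma applies to the weights listed above, and that for $k=0$
\begin{equation}\label{n}
A\sigma_i^{-1}+t^{\frac{1+\delta}2}A\tilde\mu\,\sigma_i^{-1}\lesssim t^2e^\Lambda\jb\eta^{-5/4}\jb{\eta/N}^n .
\end{equation}
This is possible by the same argument, since $\sigma_i^{-1}\approx t^2\jb\eta^{-5/4}\jb{\eta/N}^{9/4}$. The following composition estimate is a variant of those in \cite{BRS}.

\begin{lemma}\label{lm:comp}
Let $F$ be a compactly supported Gevrey function of one variable. Let $g$ be real, supported in $J_3$, with $\|g\|_n\le1$. Then $\|F(\cdot+g)-F\|_n\lesssim\|g\|_n$.
\end{lemma}
\begin{proof}
Let $E_\tau=e^{i\tau g}-1$ and $x_\tau=\|E_\tau\|_n$. For $|\tau|\le1$ the power series gives $x_\tau\lesssim\|g\|_n$. Choose $s_1\in(s,s_*)$ and put $\vartheta=2^{s_1}-1>\vartheta_1$. By \eqref{conc}, H\"older's inequality and $\|E_\tau\|\lesssim1$,
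\[
\|E_\tau^2\|_n\lesssim x_\tau\|e^{\vartheta\Lambda}E_\tau\|\lesssim x_\tau^{1+\vartheta}.
\]
Since $E_{2\tau}=2E_\tau+E_\tau^2$, we get $x_{2\tau}\le Cx_\tau(1+x_\tau)^\vartheta$. Iteration gives $\log(1+x_\tau)\lesssim\jb\tau^{s_1}$. Inserting this in the same inequality gives $x_\tau\lesssim\|g\|_ne^{C|\tau|^{s_1}}$. Finally,
\[
F(v+g)-F(v)=\frac1{2\pi}\int\hat F(\tau)e^{i\tau v}E_\tau(v)\,d\tau .
\]
Multiplication by $e^{i\tau v}$ has norm at most $Ce^{C|\tau|^s}$, and $|\hat F(\tau)|\lesssim e^{-c|\tau|^{s_*}}$.
\end{proof}

\section{Proof of Nonlinear Stability}\label{sc:non}
We change variables, bound the new velocity field in terms of the vorticity, close an energy estimate, and pass to the limit $t\to\infty$.

\subsection{The change of variables}
Choose a real Gevrey function $\varphi$ with $\hat\varphi(\zeta)=1+O(|\zeta|^3)$, supported in an interval around $0$ of length less than $\operatorname{dist}(J_2,\pa J_3)$. Let $P$ be the multiplier $\hat\varphi(\eta/N)$. As long as $\tilde\o$ is supported in $\T\times J_3$ and uniformly small, $\tilde U$ is small in $C^1(J_4)$ by \eqref{mean}. The equation
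\begin{equation}\label{gauge}
g=-Pp,\qquad p(t,v)=\chi_1(v)\,\tilde U(t,v+g(t,v)),
\end{equation}
then has a unique small solution, by the contraction principle. The function $g$ is supported in $J_3$, small in $C^1_v$, and continuously differentiable in $t$. Both $g$ and $\pa_tg$ are Gevrey in $v$, because $\varphi$ is. Hence $Y=v+g$ is a diffeomorphism, equal to the identity outside $J_3$. Define
\begin{gather*}
f(t,X,v)=\tilde\o(t,X+tv,Y),\qquad \phi(t,X,v)=\chi(v)\,(\psi-\psi_0)(t,X+tv,Y),\\
a_t=a(Y)/Y',\qquad b_t=b(Y)Y',\qquad \rho_t=\rho(Y)Y',\\
q=-\pa_tg/Y',\qquad \pa_v^t=\pa_v-t\pa_X .
\end{gather*}
The Fourier variables and the operators of the previous sections now refer to $(X,v)$. Let $\G$ act on the mode $k\neq0$ as $e^{iktv}\chi G_k\chi e^{-iktv}$, and vanish on the zero mode. Then $\K=-\Gamma\pa_X\G\rho$. By Lemmas \ref{lm:block} and \ref{lm:green}, for every moderate $w$,
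\begin{equation}\label{G}
\|wD^2\G h\|+\|w\sigma_2^{-1}\K h\|\lesssim\|wh\| .
\end{equation}

\begin{claim}
As long as $f$ is supported in $\T\times J_1$,
\begin{gather}
\pa_tf+\K f=-Z\cdot\nabla f+H,\label{f}\\
\phi=\G\big[\rho_tf-\pa_v^t\big((a_t-a)\pa_v^t\phi\big)-(b_t-b)\pa_X^2\phi\big],\label{phi}
\end{gather}
where
\begin{gather*}
Z=\frac\chi{\rho_t}\big(\pa_v\phi,-\pa_X\phi\big)+\big((1-P)p-tq,\ q\big),\\
H=(\Gamma(Y)-\Gamma)\pa_X\phi+\Gamma\pa_X(\phi-\G\rho f).
\end{gather*}
\end{claim}
\begin{proof}
In the new variables $\pa_x=\pa_X$ and $\pa_y=\pa_v^t/Y'$, while $\pa_t$ becomes $\pa_t-v\pa_X+q\pa_v^t$. On $J_1$ we have
\begin{equation}\label{resid}
U(t,Y)-v=g+p=(1-P)p .
\end{equation}
So the transport equation in \eqref{sys} becomes $\pa_tf+Z\cdot\nabla f=\Gamma(Y)\pa_X\phi$, which is \eqref{f}. The elliptic equation keeps its form, with coefficients $a_t,b_t,\rho_t$ and with $\pa_v^t$ in place of $\pa_y$. Move the differences $a_t-a$ and $b_t-b$ to the right-hand side. They are supported in $J_3$, where $\chi=1$, and we obtain \eqref{phi}.
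\end{proof}

Let $\ep_1$ be a small constant, to be fixed below. We assume that on $[1,T]$
\begin{equation}\label{boot}
\operatorname{supp}f\subset\T\times J_1,\qquad \|Af\|+\|\jb\eta g\|_n\le\ep_1 .
\end{equation}
At $t=1$ the functions $f$ and $g$ are Gevrey and of size $O(\ep)$, so these norms are $O(\ep)$. By Lemma \ref{lm:pers} and $s<s_*$, all the norms below are finite and continuous in time. Implicit constants do not depend on $T$, $\ep$ or $\ep_1$. Lemmas \ref{lm:prod} and \ref{lm:comp} give, for every Gevrey function $F$ on $I$,
\begin{equation}\label{coef}
\|F(Y)(Y')^j-F\|_n\lesssim\ep_1,\qquad j=-1,0,1 .
\end{equation}
Thus multiplication by any of our coefficients is bounded for the admissible weights listed in Section \ref{sc:wei}, and multiplication by the difference in \eqref{coef} has norm $O(\ep_1)$.

\subsection{Bounds on the velocity}
\begin{lemma}\label{lm:ell}
For $w=A$ and for $w=A\tilde\mu$,
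\[
\|wD^2\phi\|+\|w\jb\eta p\|+\|w\,\chi_1\tilde U'(Y)\|\lesssim\|wf\|,\qquad \|w\sigma_2^{-1}H\|\lesssim\ep_1\|wf\| .
\]
\end{lemma}
\begin{proof}
Apply \eqref{G} to \eqref{phi}. The symbol of $\pa_v^t$ is bounded by $D$, and $wD$ is admissible. So \eqref{coef} gives
\[
\|wD^2(\phi-\G\rho f)\|\lesssim\ep_1\|wf\|+\ep_1\|wD^2\phi\| .
\]
For small $\ep_1$ this proves the bound on $\phi$. The bound on $H$ follows from it and from \eqref{coef}.

By \eqref{mean},
\[
p=\frac{\chi_1}{(a\rho)(Y)}\int^v\rho_tf_0\,dv,\qquad
\tilde U'(Y)=\frac{f_0}{a(Y)}+\Big(\frac1{a\rho}\Big)'(Y)\int^v\rho_tf_0\,dv .
\]
On $J_4$ the primitive is a convolution with a smoothly truncated Heaviside function, which is a bounded Fourier multiplier. Now apply \eqref{coef} to $p$, to $\pa_vp$ and to $\chi_1\tilde U'(Y)$.
\end{proof}

\begin{lemma}\label{lm:q}
We have
\[
\|\jb\eta g\|_n\lesssim\|Af\|,\qquad \|\pa_tg\|_n^*+\|q\|_n^*+\|\chi_1(\pa_t\tilde U)(Y)\|_{-36}^*\lesssim t^{-3}\|Af\| .
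\]
\end{lemma}
\begin{proof}
Since $\hat\varphi$ decays rapidly, $P$ is bounded from any of the norms $\|\cdot\|_j$ to any other, and likewise for the starred norms. The first bound therefore follows from \eqref{Alow} and Lemma \ref{lm:ell}. The same two statements give
\[
\|\pa_X\phi\|_{-36}\lesssim t^{-2}\|Af\|,\qquad \|\pa_v^t\phi\|_{-36}\lesssim t^{-1}\|Af\| .
\]
By \eqref{mean}, on $J_3$,
\[
(\pa_t\tilde U)(Y)=\frac{\pa_v(a_t\,\pa_X\phi\,\pa_v^t\phi)_0}{(a\rho^2)(Y)\,Y'} ,
\]
and Lemma \ref{lm:prod} gives the bound on $\pa_t\tilde U$. Next we differentiate \eqref{gauge}:
\[
\pa_tg=-\dot Pp-P\big[\chi_1(\pa_t\tilde U)(Y)\big]-P\big[\chi_1\tilde U'(Y)\,\pa_tg\big].
\]
The symbol of $\dot P$ is $O(t^{-1}|\eta/N|^{9/4}\jb{\eta/N}^{-j})$ for every $j$, and $N^{9/4}=t^2$. Hence
\[
\|\dot Pp\|_n^*\lesssim t^{-3}\|\jb\eta p\|_{-18}\lesssim t^{-3}\|Af\|.
\]
By Lemmas \ref{lm:prod} and \ref{lm:ell}, the last term has $\|\cdot\|_n^*$ norm at most $C\ep_1\|\pa_tg\|^*_{-36}$, and we absorb it. The bound on $q$ follows from \eqref{coef}.
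\end{proof}

\begin{corr}\label{cr:Z}
The components $Z^1,Z^2$ of $Z$ satisfy
\begin{equation}\label{Zhigh}
\|A\sigma_i^{-1}Z^i\|\lesssim\|Af\|,\qquad \|A\tilde\mu\,\sigma_i^{-1}Z^i\|\lesssim\|\mu Af\| .
\end{equation}
For every $\vartheta<1$ and every $j$,
\begin{equation}\label{Zlow}
\sum_k\int e^{\vartheta\Lambda}\jb\xi^j\big(|\hat f|+t^2|\hat Z|+t^2|\hat\phi|\big)\,d\eta\lesssim\|Af\| .
\end{equation}
\end{corr}
\begin{proof}
For the nonzero modes, \eqref{Zhigh} follows from Lemma \ref{lm:ell} and \eqref{coef}. For the zero mode, $|1-\hat\varphi(\eta/N)|\lesssim\jb\eta\sigma_1$, so Lemma \ref{lm:ell} controls $(1-P)p$. The terms $q$ and $tq$ are controlled by Lemma \ref{lm:q} and \eqref{n}, since $t^{-(1+\delta)/2}\le\mu$. The bound \eqref{Zlow} follows from $\sigma_i+D^{-2}\lesssim t^{-2}\jb\xi^3$ for $k\ne0$, the same bound on $\sigma_i$ for $k=0$, \eqref{Alow} and the Cauchy--Schwarz inequality.
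\end{proof}

\subsection{The energy estimate}
The Fourier transform of $Z\cdot\nabla f$ at $\xi$ is a convolution of $\hat Z(\xi-\xi')$ with $i\xi'\hat f(\xi')$. Write $Z\cdot\nabla f=\N_T+\N_R$, where the transport term $\N_T$ is the contribution of the symmetric set
\[
\Sigma=\big\{(\xi,\xi'):\ |\xi-\xi'|\le\tfrac14\min(|\xi|,|\xi'|)\big\}.
\]
Outside $\Sigma$ we have $|\xi'|\le5|\xi-\xi'|$. Let $\vartheta=\vartheta_5$. Let $\gamma=\gamma_0(|\xi|/t^2)$, where $\gamma_0$ is smooth and nondecreasing, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. Put $\tilde A=\gamma e^\Lambda$. On the support of $\gamma$,
\begin{equation}\label{high}
A\approx e^\Lambda,\qquad \mu^2\approx R\ge1,\qquad \sigma_2\lesssim t^{-1}.
\end{equation}

\begin{lemma}\label{lm:nl}
We have
\begin{gather}
\|\mu^{-1}AH\|+\|\mu^{-1}A\N_R\|+\|\mu^{-1}A(1-\gamma)\N_T\|\lesssim\ep_1\|\mu Af\|,\label{nl1}\\
\big|\operatorname{Re}(\tilde A\N_T,\tilde Af)_{L^2}\big|\lesssim\ep_1\|\mu Af\|^2 .\label{nl2}
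\end{gather}
\end{lemma}
\begin{proof}
The bound on $H$ follows from Lemma \ref{lm:ell} and $\sigma_2\lesssim\mu\tilde\mu$.

In $\N_R$, the component $Z^1$ multiplies $\pa_Xf$, so only $k'\neq0$ contributes to it. Thus \eqref{echo} applies to both components. Together with \eqref{conc} and the temperedness of $M$ and $\mu$, it gives
\[
(\mu^{-1}A)(\xi)\lesssim(A\tilde\mu\,\sigma_i^{-1})(\xi-\xi')\,e^{\vartheta\Lambda(\xi')}\jb{\xi'}^C .
\]
Young's inequality, \eqref{Zhigh} and \eqref{Zlow} give the bound on $\N_R$.

On the support of $1-\gamma$ we have $m\jb\xi\lesssim t^2m\varpi\lesssim t^2\mu^2$ by Lemma \ref{lm:echo}. Since $m(\xi')\ge1$, it follows that there, on $\Sigma$,
\[
(\mu^{-1}A)(\xi)\,|\xi'|\lesssim t^2(\mu A)(\xi')\,e^{\vartheta\Lambda(\xi-\xi')}\jb{\xi-\xi'}^C .
\]
Young's inequality and \eqref{Zlow} complete the proof of \eqref{nl1}.

Since $Z$ is real and $\Sigma$ is symmetric, the real part in \eqref{nl2} is a constant multiple of
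\[
\iint_\Sigma\overline{\hat f(\xi)}\,\hat f(\xi')\;i\hat Z(\xi-\xi')\cdot\big(\tilde A(\xi)^2\xi'-\tilde A(\xi')^2\xi\big)\,d\xi\,d\xi' ,
\]
where the integrals include the sums over $k$ and $k'$. The last factor vanishes unless $|\xi|,|\xi'|\ge\frac45t^2$, and there $e^\Lambda\le A$. We have $|\nabla(\tilde A^2)|\lesssim\jb\xi^{s-1}e^{2\Lambda}$. By the mean value theorem and \eqref{conc}, the last factor is therefore bounded by
\[
C|\xi-\xi'|\,e^{\vartheta\Lambda(\xi-\xi')}\,\jb\xi^{s/2}e^{\Lambda(\xi)}\,\jb{\xi'}^{s/2}e^{\Lambda(\xi')}.
\]
Now use \eqref{Zlow} and $t^{-2}\jb\xi^s\le\mu^2$.
\end{proof}

\begin{proposition}\label{pr:boot}
If $\ep_1$ is small enough and \eqref{boot} holds on $[1,T]$, then on this interval
\[
\|Af\|+\|\jb\eta g\|_n\le C\ep,
\]
and $f$ and $\tilde\o$ are supported within distance $C\ep$ of $\T\times J$.
\end{proposition}
\begin{proof}
By \eqref{G} and \eqref{high},
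\begin{equation}\label{err}
\|\mu^{-1}A\dot\gamma f\|+\|A\gamma\K f\|+\|\mu^{-1}A\K\gamma f\|\lesssim t^{-1}\|Af\| .
\end{equation}
For the third term we used \eqref{G} with $w=\mu^{-1}A\sigma_2$.

We estimate the high frequencies directly. Since $\pa_t\tilde A\le-\delta R\tilde A$, equation \eqref{f}, Lemma \ref{lm:nl} and \eqref{err} give
\[
\frac d{dt}\|\tilde Af\|^2+\delta\|R^{1/2}\tilde Af\|^2\lesssim\ep_1\|\mu Af\|^2+t^{-2}\|Af\|^2 .
\]
The remaining part $h=(1-\gamma)f$ solves
\[
\pa_th+\K h=(1-\gamma)(H-\N_T-\N_R)-\dot\gamma f+\gamma\K f-\K\gamma f .
\]
We apply Corollary \ref{cr:lin} to it, using Lemma \ref{lm:A}, \eqref{nl1} and \eqref{err}. Adding the two estimates and using \eqref{high}, we obtain for $T'\le T$
\[
\|Af(T')\|^2+\int_1^{T'}\|\mu Af\|^2dt\lesssim\ep^2+\ep_1\int_1^{T'}\|\mu Af\|^2dt+\int_1^{T'}t^{-2}\|Af\|^2dt .
\]
For small $\ep_1$, Gronwall's inequality gives $\|Af\|\lesssim\ep$. Lemma \ref{lm:q} gives the bound on $g$.

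By \eqref{Zlow}, the radial velocity in $\T\times J_3$ is $O(\ep t^{-2})$. So the particles which start in $\T\times J$ stay within distance $C\ep$ of it. On either side of the region that they occupy, $\o$ keeps the constant value which $\bar\o$ has on that side of $J$. This gives the support of $\tilde\o$, and that of $f$ follows because $|g|\lesssim\ep$.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $\ep_1$ as in Proposition \ref{pr:boot}, and let $\ep_0$ be much smaller. The proposition strictly improves \eqref{boot}, and it keeps $\tilde\o$ small, so that \eqref{gauge} remains solvable. By continuity, its conclusion holds for all $t\ge1$. Let $J'$ be a fixed small neighborhood of $J$ which contains all the supports and is contained in $Y(t,J_1)$.

By \eqref{Zlow}, Lemma \ref{lm:ell} and Lemma \ref{lm:q}, in every $C^j$ norm,
\[
\phi,\ Z,\ \pa_tf,\ (1-P)p=O(\ep t^{-2}),\qquad \pa_tg,\ \pa_t\tilde U=O(\ep t^{-3}).
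\]
Here we used $\pa_tf=-Z\cdot\nabla f+\Gamma(Y)\pa_X\phi$, and the fact that $\pa_t\tilde U$ is supported in $J'$ by \eqref{mean}. Consequently $f=f_\infty+O(\ep t^{-1})$ and $U=U_\infty+O(\ep t^{-2})$, with $U_\infty-\bar U=O(\ep)$. Let $\u_\infty$ be the flow \eqref{col} with angular velocity $U_\infty$. The mean of $\u$ in $x$, taken componentwise in cylindrical coordinates, is $\u_\infty+O(\ep t^{-2})$.

Let $v(t,\cdot)$ be the inverse of $Y(t,\cdot)$. By \eqref{resid}, $v(t,y)=U_\infty(y)+O(\ep t^{-2})$ on $J'$, in every $C^j$. Therefore, on $\T\times J'$,
\[
\tilde\o(t,x+tU_\infty,y)=f\big(t,x+t(U_\infty-v),v\big)=f_\infty(x,U_\infty(y))+O(\ep t^{-1}).
\]
Outside this set $\tilde\o=0$. This proves \eqref{scat}.

On $\T\times J_3$ we have $\psi-\psi_0=\phi(t,x-tv,v)$. Hence $\psi-\psi_0$ and $\pa_x\psi$ are $O(\ep t^{-2})$ there, and $\pa_y(\psi-\psi_0)=O(\ep t^{-1})$. Outside $\T\times J_2$, the function $\psi-\psi_0$ solves the homogeneous elliptic equation in \eqref{red} and vanishes at the wall. In Cartesian coordinates this equation is uniformly elliptic, with smooth coefficients in the closed disc. The maximum principle and the gradient estimate give $\nabla(\psi-\psi_0)=O(\ep t^{-2})$ outside $\T\times J_3$. In view of \eqref{vel}, this proves \eqref{damp}.

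The last assertion of the theorem holds because $\ell$-stability was used only in the proof of \eqref{lap}, for bounded $k$.
\end{proof}

\end{document}
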